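# Boundary Regularity for Biholomorphisms of Pseudoconvex Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every biholomorphism between bounded pseudoconvex domains with smooth boundary in $\mathbb C^n$ extends to a smooth diffeomorphism of the closures. No regularity of the $\bar\partial$-Neumann problem is assumed. It follows that a homeomorphism between two such boundaries that solves the $\bar\partial_b$ equation is a smooth CR equivalence.

**Contents**

1. Introduction
2. Estimates on Holomorphic Discs
3. The Normal Vector Fields
4. Estimates along Transversal Lines
5. Estimates for Commutators
6. Hölder Regularity
7. An Extension Theorem

Appendix A. Comparison with the Levi Form

## 1. Introduction

In [H], Hladky found sharp estimates for the $\bar\partial_b$-Neumann problem on the unit ball of the Heisenberg group. He placed two geometric structures on one manifold and compared them at the unit scale of a transverse hyperbolic metric. His estimates degenerate on an exceptional part of the boundary, so they do not give global regularity.

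Degeneration on an exceptional set also limits the $\bar\partial$-Neumann problem. There it obstructs the best known purpose of the regularity theory, which is to show that the CR geometry of the boundary is an invariant of the domain. We settle that question by comparing two boundary structures on one manifold directly.

Fefferman [F] proved that biholomorphisms of strictly pseudoconvex domains extend smoothly to the boundary. Bell and Ligocka [BL] and Bell [Be] reduced the pseudoconvex case to Condition R, the global regularity of the Bergman projection, for one of the two domains. Condition R holds for domains of finite type [Cat] and for domains with a defining function that is plurisubharmonic on the boundary [BS1]. It fails for the worm domains, by work of Barrett [Ba2] and Christ [Ch]. Barrett [Ba1] also showed that the extension theorem is false for domains in general complex manifolds. For arbitrary smoothly bounded pseudoconvex domains in $\mathbb C^n$ the problem has remained open; see the survey [BS3].

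Our main result answers it in every dimension.

**Theorem A.** *Let $\Omega_1,\Omega_2\subset\mathbb C^n$ be bounded pseudoconvex domains with $C^\infty$ boundary. Every biholomorphism $F:\Omega_1\to\Omega_2$ extends to a $C^\infty$ diffeomorphism of the closures.*

The theorem has the following consequence for the tangential Cauchy–Riemann equation.

**Theorem B.** *Let $\Omega_1,\Omega_2$ be as above, with $n\ge2$. Every homeomorphism $f:\partial\Omega_1\to\partial\Omega_2$ with $\bar\partial_bf=0$ in the sense of distributions is a $C^\infty$ diffeomorphism. The domains are biholomorphic if and only if their boundaries are smoothly CR equivalent.*

Each domain has a normal vector field which, after a twist by a real line bundle, is holomorphic up to a power of the boundary distance. A reflection argument shows that the component of one normal along the other is nearly a quadratic polynomial on each normal line, nonnegative at the boundary. This leaves two degenerate possibilities. The map could behave like an inversion, or it could exchange the normal with a complex direction in the boundary. Section 6 excludes both and gives Hölder continuity. Section 7 then gives smoothness.

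Several ideas have earlier sources.

- The twisting form is D'Angelo's. Boas and Straube [BS2] discovered that it is closed on the null space of the Levi form, and Lemma 3.1 is a quantitative version of their result.
- Reflection along discs and their conormal lifts goes back to Lempert [L1] and Pinchuk–Khasanov [PK].
- Section 5 adapts Cartan's argument that a bounded domain has no nonzero holomorphic vector field complete in complex time.
- The large weight in Section 7 is Kohn's [K].
- Boundary regularity under Hölder hypotheses was studied in [L2]. We do not use that paper, and claim no priority for the last step taken alone.

## 2. Estimates on Holomorphic Discs

Put $G=F^{-1}$. We view the two domains as one complex manifold $M$ with two coordinate systems, $z$ and $w=F(z)$. Let $\rho_i$ be a smooth defining function of $\Omega_i$ that equals the signed distance near the boundary. Put $\delta_i=-\rho_i$ and $\delta=\delta_1$. Every statement below has a counterpart with the domains interchanged.

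By Diederich and Fornæss [DF], there are $\eta>0$ and functions $r_i$ such that $-r_i^\eta$ is plurisubharmonic and $r_i/\delta_i$ is smooth and positive on $\overline\Omega_i$. The Hopf lemma in the other coordinate system gives the well known bounds
$$\delta_1\le C\delta_2^\eta,\qquad \delta_2\le C\delta_1^\eta. \tag{2.1}$$

All estimates are made near the boundary, and the positive constants $c,C$ may change. A quantity is **small** if it is $O(\delta^c)$. It is $O^*(g)$ if it is $O(\delta^{-\kappa}g)$ for every $\kappa>0$. By (2.1), either $\delta_i$ may be used in these definitions.

A **disc** or **polydisc** is a holomorphic map from the unit disc or polydisc into $M$. In estimates for such a map, $\delta_i$ is evaluated at the centre unless another point is indicated.

**Lemma 2.1.** *For a disc $\Phi$, the ratio $\delta_i(\Phi(\zeta))/\delta_i(\Phi(0))$ and its reciprocal are $O^*((1-|\zeta|)^{-C})$. For a polydisc $\Phi$, every derivative of $\delta_i\circ\Phi$ at $0$ is $O^*(\delta_i)$.*

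**Proof:** The function $u=r_i^\eta\circ\Phi$ is positive and superharmonic. Since $\Phi$ is bounded, $u\ge u(0)/2$ for $|\zeta|\le c\delta_i$. Comparison with $\log(1/|\zeta|)$ gives
$$u(\zeta)\ge c\,u(0)(1-|\zeta|)/\log(C/\delta_i).$$
Interchanging $0$ and $\zeta$ by an automorphism gives the opposite bound.

On a smaller polydisc, $\delta_i\circ\Phi$ is therefore $O^*(\delta_i)$, and its derivatives of each order are bounded. Now apply
$$\|f\|_{C^k}\le C\|f\|_{C^0}^{1-k/K}\|f\|_{C^K}^{k/K}\tag{2.2}$$
with $K$ large. ∎

**Definition 2.2.** A smooth function $\phi$ on $M$ is **tame** if each derivative of $\phi\circ\Phi$ at $0$ is $O^*(1)$, uniformly over polydiscs $\Phi$ of a given dimension. It is **moderate** if $\delta^C\phi$ is tame for some $C$.

The functions $\log\delta_i$ are tame. So are functions smooth on either closure.

**Lemma 2.3.** *Let $\phi$ be tame.*

*(a) Any first derivative of $\phi$ in the $i$-th coordinates, multiplied by $\delta_i$, is tame.*

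*(b) If a moderate function is $O(\delta_1^a\delta_2^{a'})$ on a polydisc, its derivatives at the centre are $O^*(\delta_1^a\delta_2^{a'})$.*

*(c) Suppose that, in the $i$-th coordinates, $|\partial\rho_i(V)|\le s\delta_i$ and $|V|\le s\delta_i^{1/2}$, where $s\le c$. Then $V\phi$ and $\phi(p+V)-\phi(p)$ are $O^*(s)$.*

*(d) Let $\pi_s$ move each point a distance $s$ along the inward normal of $\Omega_i$. Then $\phi\circ\pi_s$ and its derivatives in $\log s$ are tame, uniformly for $0<s\le c$.*

**Proof:** For (a), Lemma 2.1 shows that $\Phi(\zeta/2)+c_\kappa\sigma\delta_i^{1+\kappa}e$ is a polydisc in $(\zeta,\sigma)$ for any unit vector $e$. Part (b) is (2.2), since the exponent in the definition of moderate does not depend on the order of differentiation. For (c), use the disc $p+c\zeta V/s$.

For (d), let $\nu$ be the inward unit normal and $\nu_0=\nu(\Phi(0))$. The holomorphic map $\Phi(\zeta)+s(\nu_0+\sigma)$, with $\sigma\in\mathbb C^n$, sends a polydisc of fixed radius into $\Omega_i$. Substitute $\sigma=\nu(\Phi(\zeta))-\nu_0$. ∎

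All the quantities estimated below are moderate. By (b), pointwise estimates for them may be differentiated at the cost of a factor $O^*(1)$. We use this repeatedly.

## 3. The Normal Vector Fields

Near $\partial\Omega_i$ let $N_i$ be the normal field of type $(1,0)$ with $\partial\rho_i(N_i)=1$. There is a unique decomposition
$$\partial\bar\partial\rho_i=\lambda_i+\alpha_i\wedge\bar\partial\rho_i+\partial\rho_i\wedge\bar\alpha_i,\qquad \lambda_i(\cdot,\bar N_i)=0,\quad \alpha_i(N_i)\in\mathbb R. \tag{3.1}$$
Extend $N_i$ and $\alpha_i$ smoothly to $\overline\Omega_i$, and put $\omega_i=\alpha_i+\bar\alpha_i$. The next lemma is proved in the appendix.

**Lemma 3.1.** *For a polydisc $\Phi$, the form $\Phi^*d\omega_i$ and the covectors $\lambda_i(\cdot,\overline{\partial_j\Phi})$ are small at $0$. Suppose $h$ is real and $dh+\Phi^*\omega_i$ is small together with its derivatives. Then $y=(\delta_i\circ\Phi)e^h$ satisfies $y^{-1}(\partial_j\bar\partial_ky)\le C\delta^c\,\mathrm{Id}$ at $0$.*

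Let $\hat M=M\times\mathbb R^2$, with fibre coordinates $h_1,h_2$ and the connection $dh_i=-\omega_i$. Define
$$y_i=\delta_ie^{h_i},\qquad A_i=-e^{-h_i}N_i,\qquad n_i=y_iA_i=-\delta_iN_i,$$
where vector fields are lifted horizontally. Translation in the fibre rescales $y_i$ and $A_i$, so we may normalise $y_1=y_2=1$ at any given point.

Call a function of $(p,\log y_1,\log y_2)$ tame if it and its fibre derivatives are tame, uniformly for bounded $\log y_i$. The fields $A_i,\bar A_i$ preserve this class. A vector field is **small** if, after normalisation, it takes tame functions to small ones.

We lift polydiscs to $\hat M$ by parallel transport along radii. By Lemma 3.1 the lifts are horizontal up to small errors.

**Lemma 3.2.** *We have $A_iy_i=1+O(\delta_i)$. Along any lifted disc, the $\bar\partial$-derivative of the vector $A_i\in T^{1,0}M$ is small. The fields $[A_i,\bar A_j]$ are small.*

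**Proof:** The first claim is immediate. Let $V=\Phi'(0)$. Up to a small multiple of $A_i$, the derivative in the second claim is
$$-\delta_i\big(\bar VN_i+\overline{\alpha_i(V)}N_i\big).$$
The vector in parentheses is bounded. By (3.1) its normal component is $-\alpha_i(N_i)\overline{\partial\rho_i(V)}$, which is small. Apply Lemma 2.3(c).

This also bounds the horizontal part of $[A_i,\bar A_j]$. Its vertical part is given by $d\omega_k(A_i,\bar A_j)$. As in Lemma 2.3(a), the vectors $\delta^\kappa n_1$ and $\delta^\kappa n_2$ are tangent to a common bidisc, so Lemma 3.1 applies. ∎

**Lemma 3.3.** *Let $\Phi$ be a lifted disc and let $\delta^{c_1}\le\varepsilon\le\frac12$, with $c_1>0$ sufficiently small. On $|\zeta|<1-\varepsilon$ there is a holomorphic vector $a_i$, in the $i$-th coordinates, with $a_i(0)=A_i$ and*
$$|a_i|\le\varepsilon^{-C}|A_i|,\qquad |\partial\rho_i(a_i-A_i)|\le\varepsilon^{-C}\delta^c|A_i|.$$

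**Proof:** Rescale so that $h_i(0)=0$. On $|\zeta|<1-\varepsilon/2$ we have $|h_i|\le C\log(1/\varepsilon)$. By Lemmas 2.1 and 3.1, the covector $\nu=e^{h_i}\partial\rho_i(\Phi)$ satisfies $|\bar\partial\nu|\le\varepsilon^{-C}\delta^c$. A Cauchy transform gives a holomorphic $\hat\nu$ this close to $\nu$, with $\hat\nu(0)=\nu(0)$.

Carleson's corona theorem [Car], whose bounds are polynomial in $\sup|\hat\nu|/\inf|\hat\nu|$, gives a holomorphic $a$ with $\hat\nu(a)=-1$ and $|a|\le\varepsilon^{-C}$. Put $V=A_i(0)-a(0)$ and $a_i=a+V+\hat\nu(V)a$. ∎

The translate $\Phi+ta_i$ is holomorphic in $(\zeta,t)$. We lift it by parallel transport in $t$. It differs from $\exp(tA_i+\bar t\bar A_i)\Phi$ by a vector with
$$\text{length }O(\varepsilon^{-C}|tA_i|),\qquad \text{normal part }O\big(\varepsilon^{-C}(\delta^c|tA_i|+|tA_i|^2)\big).\tag{3.2}$$
Lemma 2.3(c) controls the effect of this difference on tame functions. Lemma 3.1 and Stokes' theorem control the difference between the lifts.

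In particular, suppose $y_1,y_2\approx1$ and $t=t(\zeta)$ is holomorphic with $|t|\le\delta^\kappa$. Then $\Phi+ta_i$ lies in $M$, and for tame $\phi$,
$$\phi(\Phi+ta_i)=\sum_{k\le K}\frac{(tA_i+\bar t\bar A_i)^k\phi}{k!}(\Phi)+O^*(|t|^{K+1})+O(\varepsilon^{-C}\delta^c).\tag{3.3}$$
Since $a_i(0)=A_i$, adding a constant vector of size $O(\delta_i^2)$ makes the centre follow the flow exactly. This does not affect (3.3).

## 4. Estimates along Transversal Lines

Let $h(p)$ be the integral of $\omega_2$ along the inward normal of $\Omega_1$, from $p$ to a fixed level $\delta_1=r_0$.

**Lemma 4.1.** *The function $h$ is tame. If $V$ is tangent to a disc at its centre, then $(dh+\omega_2)(V)=O(1)$. If $|V|\le\delta_1$ in the first coordinates, this quantity is small.*

**Proof:** The integral has $O(\log(1/\delta))$ dyadic pieces, each tame by Lemma 2.3(d).

By Stokes' theorem, $(dh+\omega_2)(V)$ is an endpoint term $O(|V|)$ plus $\pm\int d\omega_2(V_y,\partial_y)\,dy$. Here $V_y$ is $V$ carried along the normals to height $y$. By the proof of Lemma 2.3(d), $V_y$ and $y\partial_y$ are bounded tangent vectors to a polydisc. So the integrand is $O(y^{c-1})$. In the second case it has an extra factor $\delta_1/y$. ∎

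Define the following functions on $M$:
$$x_1=n_2\log y_1,\qquad x_2=n_1\log y_2,\qquad v=\delta_2e^h,\qquad q=\delta_1/v,\qquad P=qx_1.$$
On the section $h_1=0$, $h_2=h$ we have $v=y_2$ and $P=A_2y_1$.

A **transversal line** is a complex line meeting $\partial\Omega_1$ at an angle bounded below. Near the meeting point we use a conformal coordinate $\tau=y+it$ on a half-disc $\{y>0,\ |\tau|<c\}$, so that $\delta\approx y$. Let $\bar q(\tau)$ be the maximum of $q$ on $|\sigma-\tau|\le y/2$. By Lemmas 2.1 and 4.1, $\bar q=O^*(q)$.

**Lemma 4.2.** *On each transversal line, $|\partial_{\bar\tau}P|\le Cy^{c-1}q$ and $\Delta v\le Cy^{c-2}v$. Moreover*
$$q(\sigma)\le C\,\bar q(\tau)\,|\sigma+\bar\tau|^2/y^2. \tag{4.1}$$
*In particular, $q\le C$.*

**Proof:** By Lemma 3.2, $\bar A_1A_2y_1$ is small after normalisation. The vector $\delta_1\partial_\tau$ is a bounded multiple of $n_1$ plus a small vector. With Lemma 4.1, this gives the first estimate. The second follows from Lemmas 3.1 and 4.1.

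On a smoothly bounded plane domain, if $0\le V\le C\operatorname{dist}(\cdot,\text{boundary})^{c-2}$, then the Green functions of $\Delta-V$ and $\Delta$ are comparable [An]. Comparing $v$ with the Green function with pole $\tau$ gives (4.1). Taking $\tau$ at a fixed height gives $q\le C$. ∎

**Lemma 4.3 (Reflection).** *On each transversal line, $P$ is continuous up to the boundary. Its boundary values are real and lie between the lower and upper limits of $q$, taken in $\Omega_1$.*

**Proof:** Lemmas 3.1, 3.2 and 4.1 give
$$n_1q=q(1-x_2)+O(\delta^cq),\qquad \operatorname{Re}\bar n_1x_2\le\operatorname{Re}x_2(1-\bar x_2)+C\delta^c.$$
Hence
$$2q|1-x_2|^2\le\operatorname{Re}\bar n_1\big(q(2-x_2)\big)+C\delta^c.$$
Multiply by $\delta^{s-1}$, with $s>0$ small, and integrate by parts. The divergence of $\delta^{s-1}n_1$ is $(s+O(\delta))\delta^{s-1}$. Cauchy–Schwarz and $q\le C$ then give
$$\int q|1-x_2|^2\,dm_s\le Cs,\qquad dm_s=s\,r_1^{s-1}\,dV(z).\tag{4.2}$$

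The measures $m_s$ have bounded mass. In the coordinates $w$, the density of $m_s$ is $se^\varphi$, where
$$\varphi=\log|\det G'|^2-(1-s)\log r_1,\qquad \Delta\varphi\ge c|\nabla\log r_1|^2.$$
Integrate the identity $\Delta e^\varphi=e^\varphi(|\nabla\varphi|^2+\Delta\varphi)$ against $\delta_2^2$, cut off near the boundary. The cut-off weights have uniformly bounded Laplacian. It follows that $x_1$ and $\operatorname{div}_{m_s}n_2$ are bounded in $L^2(m_s)$.

Since $\bar A_2A_1y_2$ is small,
$$x_1-1=(x_1-1)(1-\bar x_2)+n_2(\bar x_2-1)+O(\delta^c).$$
Multiply by $\chi q$, where $\chi\in C^\infty(\overline\Omega_1)$, and integrate the middle term by parts. Lemma 4.1 gives $|n_2q|\le Cq(1+|x_1|)$. So (4.2) yields
$$\int\chi(P-q)\,dm_s=O(\sqrt s).$$

Now foliate a boundary neighbourhood by parallel transversal lines. Since $P=O^*(1)$ and $\partial_{\bar\tau}P=O(y^{c-1})$, the function $P$ has a distributional boundary value on each line. By Green's formula this value depends continuously on the line. Letting $s\to0$ shows that it is real and has the stated bounds. Finally, subtract a Hölder continuous solution of the $\bar\partial$-equation with real boundary values and apply Schwarz reflection. ∎

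Put
$$\beta=-A_1^2A_2y_1,\qquad b=y_1y_2\beta.$$
Then $b$ is a tame function on $M$. When both domains are involved we write $b_1,v_1$ for $b,v$, and $b_2,v_2$ for their counterparts.

**Lemma 4.4.** *(a) The functions $x_1$ and $b$ are bounded.*

*(b) The functions $\operatorname{Im}b$, $\,y_1^2y_2A_1\beta$ and $y_1^2y_2\bar A_1\beta$ are small.*

*(c) We have $\operatorname{Re}x_1\ge-C(|b|+\delta^c)$ and $|y_2A_1A_2y_1|\le C(|b|+\delta^c)^{1/2}$.*

**Proof:** Use the normal complex line through $p$, with coordinate chosen so that $\tau(p)=\delta/2+O(\delta^2)$ and $\partial_\tau=A_1+O(|\tau|)$. Let $R=\delta^{-\kappa}$, with $\kappa$ small and fixed.

On $|\tau|<R\delta$, (4.1) gives $q\le O^*(R^2)q(p)$. By Lemmas 4.2 and 4.3, on half this region $P$ is the sum of an error $O^*((R\delta)^cR^2)q(p)$ and a holomorphic function. That function extends across the boundary with bound $O^*(R^2)q(p)$. Taylor's formula gives
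$$P=p_0+p_1\tau+p_2\tau^2+O(\delta^cq(p)),\qquad |\tau|\le\delta^{1-c},\tag{4.3}$$
where $p_0$, $p_2$ and $ip_1$ are real. Differentiating at $p$ gives $b=-2p_2\delta^2/q+O(\delta^c)$ and proves (b).

By Lemma 4.3 and (4.1), $0\le P(it)\le C\bar q(p)$ for $|t|\le\delta$. This bounds the coefficients in (4.3), so $|x_1|+|b|\le C\bar q/q$.

Suppose $|x_2|\le K$ near $p$. Then $v\ge cv(p)$ on a disc of radius $c\delta/(1+K)$. Comparison with the Green function gives $\bar q/q\le C\log(2+K)$. By symmetry and Lemma 2.1, the quantity $K(s)=\sup_{\delta\ge s}(|x_1|+|x_2|)$ satisfies
$$K(s)\le C\log(2+K(s^2)).$$
If some $K(s)$ exceeded a fixed constant, $K(s^{2^j})$ would grow like a tower of exponentials. But $K(s)\le C/s$. This proves (a), and also that $\bar q\approx q$.

The first inequality in (c) follows from $p_0\ge-C\delta^cq$. Nonnegativity of $P(\pm iT\delta)$ gives
$$|p_1|\delta/q\le C/T+CT(|b|+\delta^c),\qquad 1\le T\le\delta^{-c}.$$
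Optimising in $T$ gives the second. ∎

**Lemma 4.5.** *Along every lifted disc, $y_1y_2\,d\beta$ is small at the centre.*

**Proof:** Normalise at the centre and work on a smaller disc. Translate by $ta_1$, and let $R=\delta^{-\kappa}$ with $\kappa$ small and fixed. As $t$ increases from $0$ to $R$, (4.1) shows that $y_1y_2$ decreases by at most a factor $O^*(1)$. By Lemma 4.4(b), the change in $\beta$ is small. So it suffices to show that $\beta$ is nearly constant in $\zeta$ at $t=R$.

For $|t-R|<R/2$ we have
$$y_1=y_1(\Phi)+2\operatorname{Re}t+O(R\delta^c),$$
so $y_1^{-1}\partial_\zeta\partial_{\bar\zeta}y_1$ is small. Translate again, in the direction $a_2$. By Lemma 3.1, the Hermitian form $-y_1^{-1}\partial\bar\partial y_1$ on the resulting bidisc is nonnegative up to a small error. By Cauchy–Schwarz, $(y_2/y_1)\partial_{\bar\zeta}A_2y_1$ is small.

Differentiating twice in $t$ shows that $y_1y_2\partial_{\bar\zeta}\beta$ is small. The same holds for $\partial_\zeta\beta$ because $\operatorname{Im}b$ is small. ∎

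Combining this with Lemma 2.1, we obtain for any disc
$$|b(\Phi(\zeta))|\ge c_\kappa\varepsilon^C\delta^\kappa|b(\Phi(0))|-\varepsilon^{-C}\delta^c,\qquad |\zeta|\le1-\varepsilon,\tag{4.4}$$
for every $\kappa>0$.

**Corollary 4.6.** *We have $|b_2|\le C(|b_1|+\delta^c)^c$. There are $c_0,y_0>0$ with the following property. If $|b|\le c_0$ at height $y\le y_0$ on a normal of $\Omega_1$, then at each lower height $y'$ on that normal,*
$$|b|\le C\big((y'/y)^{1/2}+y'^{\,c}\big).$$

**Proof:** Along a normal of $\Omega_2$, Lemma 4.5 gives
$$\frac{db_j}{d\log\delta_2}=(1+\operatorname{Re}x_1)b_j+O(\delta^c),\qquad j=1,2.\tag{4.5}$$
Suppose $|b_2(p)|=s\ge\delta^{c'}$, where $c'$ is small. Follow this normal inward until $\log\delta_2$ has increased by $C\log(C/s)$. Since $b_2$ is bounded, $\operatorname{Re}x_1<-\frac12$ somewhere on the way. At that point $|b_1|\ge c$ by Lemma 4.4(c). Since $x_1$ is bounded, (4.5) gives $|b_1(p)|\ge cs^C$. This proves the first claim.

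By the counterpart of Lemma 4.4(c), it follows that $\operatorname{Re}x_2\ge-\frac12$ whenever $|b|\le c_0$ and $\delta\le y_0$. Now integrate the counterpart of (4.5) toward the boundary. ∎

Let $E_1$ be the set of $\xi\in\partial\Omega_1$ such that $|b|\ge c_0$ at all heights $y\le y_0$ on the normal over $\xi$. This set is compact. If it is empty, then $b_1$ is small everywhere, by compactness and Corollary 4.6. Define $E_2$ in the same way.

## 5. Estimates for Commutators

**Theorem 5.1.** *(a) On the normals over $E_1$, the field $[A_1,[A_1,A_2]]+\beta A_1$ is small.*

*(b) If $b_1$ and $b_2$ are small everywhere, then $[A_1,A_2]$ is small.*

*The estimates are uniform over uniformly tame families of test functions.*

**Proof:** Normalise $y_1=y_2=1$ at the given point $p$. Put
$$X=[A_1,[A_1,A_2]]+\beta(p)A_1\ \text{ in case (a)},\qquad X=[A_1,A_2]\ \text{ in case (b)}.$$
In case (a), $Xy_1=\beta(p)-\beta$ up to a small error. In case (b), $Xy_1$ and $Xy_2$ are small by Lemma 4.4(c).

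Choose a large integer $m$. Put $\varepsilon=\delta^\gamma$ and $s=\varepsilon^{1/2}$. The exponent $\gamma>0$ is chosen last, so that every error of the form $\varepsilon^{-C}\delta^c$ is at most $\varepsilon^{2m}$.

We construct lifted discs $\Phi_j$ centred at $p$, for $0\le j\le1/\varepsilon$, starting from the constant disc. They will satisfy $|y_1-1|\le Cj\varepsilon^m$. In case (b) they will also satisfy $|y_2-1|\le Cj\varepsilon^m$.

*Step 1. On $|\zeta|\le1-\varepsilon$ we have $y_2\approx1$.* Only case (a) needs proof. On $|\zeta|<1-\varepsilon/2$, translate toward the boundary:
$$\Psi=\Phi_j-\tfrac12(1-\varepsilon^{m-2})a_1.$$
By (3.2), $\Psi$ lies in $M$ and $y_1\approx\varepsilon^{m-2}$ on it. Up to a negligible displacement, $\Psi(\zeta)$ lies on the normal through $\Phi_j(\zeta)$.

The point $p$ lies over $E_1$, so $|b(\Psi(0))|\ge c_0/2$. By (4.4), $|b(\Psi(\zeta))|\ge\varepsilon^{C_0}$ for $|\zeta|\le1-\varepsilon$, where $C_0$ does not depend on $m$. If $|b(\Phi_j(\zeta))|<c_0$, Corollary 4.6 would give $|b(\Psi(\zeta))|\le C\varepsilon^{(m-2)/2}$. This is impossible for large $m$.

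Thus $|b|\approx1$ along $\Phi_j$. By Lemma 4.5, $\beta=\beta(p)+O(\varepsilon^{2m})$ there. Hence $y_2=b/(\beta y_1)\approx1$.

*Step 2. Construction of $\Phi_{j+1}$.* In the free nilpotent complex Lie group of any fixed step on the symbols $A_1,A_2$, we can write
$$\exp(s\zeta X)=\prod_k\exp\big(t_k(\zeta)A_{i_k}\big).$$
There are boundedly many factors, and the $t_k$ are polynomials of size $O(s^{1/3})$. To see this, remove homogeneous terms in order of increasing degree by iterated group commutators. In each commutator let one parameter depend on $\zeta$, and set the others equal to $s^{1/3}$. At $\zeta=0$ the resulting word cancels identically.

Take the nilpotency step large, and apply the corresponding translations (3.3) to $\Phi_j$. At each translation shrink the disc by the factor $1-\varepsilon$. We obtain a disc $\Phi_{j+1}$ centred at $p$. The fields $A_i$ commute with the fields $\bar A_k$ up to small errors. Hence, for tame $\phi$,
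$$\phi(\Phi_{j+1}(\zeta))=\sum_{k\le K}\frac{(s\zeta X+s\bar\zeta\bar X)^k\phi}{k!}\big(\Phi_j(\theta\zeta)\big)+O(\varepsilon^m),\tag{5.1}$$
where $K$ is large and $1-\theta\approx\varepsilon$.

Take $\phi=y_1$, and in case (b) also $\phi=y_2$. All terms with $k\ge1$ are then $O(\varepsilon^{2m})$, where in case (a) we use Lemma 4.5. This completes the induction.

*Step 3.* Let $d_j=\partial_\zeta(\phi\circ\Phi_j)(0)$. Differentiating (5.1) gives
$$d_{j+1}=\theta d_j+sX\phi(p)+O^*(\varepsilon^m).$$
Every $d_j$ is $O^*(1)$ because $\phi$ is tame. After $\lfloor1/\varepsilon\rfloor$ steps we obtain $X\phi(p)=O^*(\varepsilon/s)=O^*(\delta^{\gamma/2})$. ∎

## 6. Hölder Regularity

Put $Y_i=A_i+\bar A_i$. Its flow $\Gamma^i_s$ moves along the inward normals of $\Omega_i$, and $Y_iy_i=2+O(\delta_i)$. By Lemma 2.3(d), composition with $\Gamma_s^i$ preserves tameness uniformly for $s\ge0$, as long as the flow stays near the boundary.

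We first exclude inversions.

**Lemma 6.1.** *The sets $E_1$ and $E_2$ are empty.*

**Proof:** Suppose $\xi\in E_1$. Let $p_t$ be the integral curve of $Y_1$ over the normal at $\xi$. Parametrise it so that $p_t\to\xi$ as $t\to0$, and set $h_1=h_2=0$ at its upper end. Then $y_1=2t+O(t^2)$. Since $|b|\ge c_0$, Lemma 4.5 gives
$$\beta=\beta_0+O(t^c),\qquad |\beta_0|\approx1,\qquad y_2\approx1/t.$$
By Theorem 5.1(a) and Lemma 3.2, for tame $\phi$,
$$\big([Y_1,[Y_1,A_2]]\phi\big)(p_t)=-\beta\,A_1\phi(p_t)+O(t^{c-1}).\tag{6.1}$$

*A field on $E_1$.* Put $Z(t)=A_2z(p_t)=O(t)$. The functions $Y_1z$ and $Y_1^2z$ are smooth in $(z,h_1)$. So (6.1) gives $Z''=O(t^{c-1})$. Therefore
$$\Xi:=\frac{n_2z}{b}=\frac{A_2z}{\beta y_1}$$
converges uniformly along the normals over $E_1$ to a continuous map $\Xi_0:E_1\to\mathbb C^n$.

*This field vanishes.* Suppose not, and choose $\xi$ to maximise $|\Xi_0|^2e^{|z|^2}$ on $E_1$. For $p_k\to\xi$ on its normal, consider the discs
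$$g_k(\zeta)=G\big(F(p_k)+c\zeta\,n_2w(p_k)\big).$$
A subsequence converges to a holomorphic map $g$ into $\partial\Omega_1$ with $g(0)=\xi$. It is nonconstant because $\Xi_0(\xi)\ne0$. By (4.4) and Corollary 4.6, its image lies in $E_1$.

Lift $g_k$ with $h_1(0)=0$, and translate it by $ta_1$, where $t>0$ is fixed and $k$ is large. On the translated disc, $y_1=2t(1+O(t^c))$. By Lemmas 3.2 and 4.5, $\bar\partial\Xi=O(t^c)$ there. By (3.2), the values of $\Xi$ on this disc converge to $\Xi_0\circ g$ as $k\to\infty$ and then $t\to0$.

So $\Xi_0\circ g$ is holomorphic near $0$. Then $\log|\Xi_0\circ g|^2+|g|^2$ cannot have a maximum at $0$. This contradiction shows that $\Xi_0=0$.

*Conclusion.* Fix a small $T$. For $t\le T$ put
$$u(t)=\big(A_2(w\circ\Gamma^1_{T-t})\big)(p_t).$$
The test function here is smooth in $(z,h_1)$ up to the boundary. Since $Z(t)=o(t)$, we have $u(t)=o(t)$ as $t\to0$.

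Differentiation in $t$ replaces $A_2$ by its bracket with $Y_1$. Use (6.1) and the smallness of $[Y_1,A_1]$ to get
$$u''(t)=-\beta_0A_1w(p_T)+O(t^{c-1}).$$
Consequently
$$u(T)=-\tfrac12\beta_0T^2A_1w(p_T)+O(T^{1+c}).$$
On the other hand, $u(T)=A_2w(p_T)=O(T\delta_2)$. Thus $A_1w(p_T)=O(T^{c-1})$, so $h_2$ is bounded along the normal. But then $\delta_2=y_2e^{-h_2}\to\infty$, which is absurd. ∎

Now $b_1$ and $b_2$ are small, so Theorem 5.1(b) applies. Also $\operatorname{Re}x_i\ge-C\delta^c$ by Lemma 4.4(c). Hence, up to a bounded factor, $y_2$ is nondecreasing along $Y_1$ and $y_1$ is nondecreasing along $Y_2$. In particular, $v\le C$.

**Lemma 6.2.** *We have $|n_2z|\le Cv^c$.*

**Proof:** Along a normal of $\Omega_1$, put $Z=A_2z$ with $h_2=h$. Theorem 5.1(b) gives
$$|\partial_yZ|\le C|Z|+Cy^{c-1}/v.$$
For $y'\ge y$ we have $v(y')\ge c\max(v(y),y')$. Integration from the fixed upper level gives $|Z|\le Cv^{c-1}$. Finally, $n_2z=vZ$. ∎

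Let $S_1$ be the set of $\xi\in\partial\Omega_1$ along whose normal $v$ does not tend to zero. On such a normal $v\approx1$, with constants depending on $\xi$. Define $S_2$ in the same way, and put $\psi_i=\log(1/\delta_i)$.

**Lemma 6.3.** *There is $\gamma>0$ such that, on the normal over any $\xi\in S_1$,*
$$\psi_2\ge(1+\gamma)\psi_1-C_\xi.$$

**Proof:** Work on the normal complex line, with $\tau=0$ at $\xi$, and let $f(\tau)$ be the restriction of $F$. By (4.1), $q\le C|\tau|$.

We have $|\Delta h|\le C(|f'|^2+y^{c-2})$. The right side is dominated by the Laplacian of a bounded function, a multiple of $|f|^2-Cy^c$. So there is a holomorphic $H$ with $\operatorname{Re}H=h+O(1)$.

Extend the boundary values of $\partial\rho_1$ on the line to a smooth covector $\hat\theta$ with $\bar\partial\hat\theta=O(y^K)$ for every $K$. Put
$$\vartheta=e^{-H}\hat\theta\,(F')^{-1},\qquad \nu=e^{h-H}\partial\rho_2(f),\qquad W=\vartheta\wedge\nu,$$
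and let $Q=\vartheta(N_2)/\nu(N_2)$. Then $|\nu|\approx1$ and $|\vartheta|\approx|Q|+|W|$.

We have $Q=P+O(y|Z|)$, and $y|Z|$ is small by Lemma 6.2. So $Q$ is continuous with nonnegative boundary values. Lemma 2.3(c) gives $W=O^*(q\delta_2^{1/2})$. In particular $W=O(y^c)$ and $|\vartheta|\le C|\tau|$.

Up to errors $O(y^K)$, Lemmas 3.1 and 4.1 give
$$|\bar\partial W|\le Cy^{c-1}|\vartheta|,\qquad |\bar\partial Q|\le C|W|/y+Cy^{c-1}|\vartheta|.\tag{6.2}$$

We use an elementary fact. If $g=O(|y|^{c-1}|\tau|^a)$ on a full disc and $a+c$ is not an integer, then $\bar\partial u=g$ has a continuous solution $u=O(|\tau|^{a+c})$. It is obtained by subtracting Taylor terms from the Cauchy kernel.

Suppose $|\vartheta|\le C|\tau|^a$, with $1\le a\le2$. Extend $W$ by zero to $y<0$. It differs from such a solution by a holomorphic function, which is $O(|\tau|^{a+c})$ for $y<0$ and hence everywhere. So $W=O(|\tau|^{a+c})$. Interpolating with $W=O(y^c)$ gives $W=O(y^{c'}|\tau|^a)$.

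Now reflect $Q$ and use (6.2) again. We get
$$Q=p_1\tau+p_2\tau^2+O(|\tau|^{a+c''}).$$
Nonnegativity on the boundary forces $p_1=0$. Thus $a$ improves to $\min(2,a+c'')$. After finitely many steps,
$$Q=O(|\tau|^2),\qquad W=O(|\tau|^{2+\gamma})$$
for some $\gamma>0$.

On the normal, $|e^H\vartheta(f')|\approx1$. Also $e^h\partial\rho_2(f')=O(v/y)$ and $|f'|\le C/y$. Therefore
$$c\le C|Q|/y+Ce^h|W|/y\le Cy+Ce^hy^{1+\gamma}.$$
It follows that $\delta_2=ve^{-h}\le Cy^{1+\gamma}$. ∎

Lemma 6.3 and its counterpart give opposite comparisons between the two boundary distances. We now show that they are incompatible.

**Lemma 6.4.** *The sets $S_1$ and $S_2$ are empty.*

**Proof:** For $s\ge0$, put
$$T(p,s)=h_1(p)-h_1(\Gamma_s^2p)=\psi_1(p)-\psi_1(\Gamma_s^2p)-\log\frac{y_1(\Gamma_s^2p)}{y_1(p)}.\tag{6.3}$$
The last logarithm is bounded below. For any function $\phi$,
$$Y_1(\phi\circ\Gamma_s^2)=(Y_1\phi)\circ\Gamma_s^2+\int_0^s\big([Y_1,Y_2](\phi\circ\Gamma^2_{s-\sigma})\big)\circ\Gamma_\sigma^2\,d\sigma.$$
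Take $\phi=h_1$. The functions $h_1\circ\Gamma_s^2$ are uniformly tame up to additive constants, as in Lemma 4.1. We also have $Y_1h_1=O(\delta_1/y_1)$. By Theorem 5.1(b) and the monotonicity of $y_1$,
$$|y_1Y_1T(p,s)|\le C\,\delta_2(\Gamma_s^2p)^c.\tag{6.4}$$

Suppose $S_2$ is nonempty. On the normal of $\Omega_2$ over one of its points, $y_1$ is constant up to a bounded factor. By Lemma 6.3, $\psi_1-(1+\gamma/2)\psi_2\to+\infty$ along this normal. Choose points $p_k$ on it, tending to the boundary, at which this function is at least as large as at all higher points. Normalise $y_2(p_k)=1$. Then
$$T(p_k,s)\ge(1+\gamma/2)\log s-C\tag{6.5}$$
for $s\ge1$, as long as the flow stays near the boundary.

On the other hand, Lemma 6.2 gives $|T|\le C\int v^c\,|d\psi_2|$ along this normal. By Lemmas 4.1 and 4.4(a), $\log v$ is Lipschitz in $\psi_2$ there. Applying (6.5) with a large fixed $s$ shows that $v(p_k)\ge c$.

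Hence $v\approx1$ on the normal of $\Omega_1$ above $p_k$, uniformly in $k$. After passing to a subsequence, the feet of these normals converge to a point $\xi\in S_1$.

Fix $\kappa>0$ with $(1+\gamma/2)(1-\kappa)>1$, and let $L$ be large. Flow from $p_k$ along $Y_1$ to the first point $p_k^*$ at which $\psi_2=L$. By (2.1), the points $p_k^*$ lie in a compact subset of $M$. Their limit points lie on the normal over $\xi$. So Lemma 6.3 gives $\psi_1(p_k^*)\le L+C$ for large $k$.

Put $s=e^{(1-\kappa)L}$. Between $p_k$ and $p_k^*$ we have $y_2\approx1$, and therefore
$$\delta_2(\Gamma_s^2p)\approx s\,\delta_2(p)\le e^{-\kappa L}.$$
Integrate (6.4) along this segment, using (2.1). The change in $T$ is $O(Le^{-c\kappa L})$. By (6.5) and (6.3),
$$(1+\gamma/2)(1-\kappa)L-C\le T(p_k^*,s)\le L+C.$$
This is impossible for large $L$. ∎

**Corollary 6.5.** *The maps $F$ and $G$ are Hölder continuous. Moreover $\delta_1\approx\delta_2$, $q\approx1$, and $h$ extends continuously to $\overline\Omega_1$.*

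**Proof:** By Lemma 6.4, monotonicity and compactness, $v_1,v_2\to0$ uniformly. Lemmas 6.2 and 2.3(c) give
$$\delta_2|G'|\le Cv_1^c+C\delta_2^{1/2},\qquad \delta_1|F'|\le Cv_2^c+C\delta_1^{1/2}.\tag{6.6}$$
Thus $h=o(\psi_1)$. The inequality $v_1\ge c\delta_1$ and its counterpart now give $\delta_2=\delta_1^{1+o(1)}$. So $v_i=\delta^{1+o(1)}$, and both sides of (6.6) are small.

It follows that $F$ and $G$ are Hölder continuous and that the integral defining $h$ converges uniformly. Applying $v_i\ge c\delta_i$ once more gives $\delta_1\approx\delta_2$. ∎

## 7. An Extension Theorem

Let $\mu>0$ be the supremum of the exponents for which both $F$ and $G$ lie in the corresponding Hölder class on the closure. We must show that $\mu=\infty$.

Suppose $\mu$ is finite, and put $k=\lfloor\mu\rfloor+1$. Regard $U_1=(F')^{-1}$ as a function of $z$ and $U_2=F'$ as a function of $w$. Let $D$ denote holomorphic differentiation in the respective coordinates. Then
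$$D^jU_i=O^*(1+\delta^{\mu-1-j}).$$
Fix $\kappa$ with $0<\kappa<\min(\frac12,\mu,k-\mu)$.

**Lemma 7.1.** *Regarding the columns of $D^kU_1$ as vector fields on $\Omega_1$, we have*
$$|\partial\rho_1\cdot D^kU_1|\le C\big(\delta|D^kU_1|+|D^{k-1}U_1|+|D^{k-1}U_2|+\delta^{\mu+\kappa-k}\big).$$

**Proof:** By polarisation it suffices to consider derivatives along transversal lines. Let $f$ be the restriction of $F$ to such a line.

Suppose that $\Xi$ is continuous up to the boundary and that $\bar\partial\Xi$ vanishes there to infinite order. Suppose also that $\operatorname{Im}\Xi=\chi(f)$ on the boundary, with $\chi$ smooth. We claim that
$$|\Xi^{(k)}|\le C|f^{(k)}|+Cy^{\mu+\kappa-k}.\tag{7.1}$$
Centre the coordinate at the nearest boundary point. Split $f$ into its Taylor polynomial and a remainder, and linearise $\chi$ in the remainder. On the boundary this gives
$$\chi(f)=\operatorname{Im}(c\cdot f+\text{polynomial})+O(|t|^{\mu+\kappa}),$$
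with bounded coefficients. The Schwarz integral formula now gives (7.1). In particular $\Xi$ is Hölder of every order below $\mu$.

Take $\hat\theta$ as in Lemma 6.3, and put $\vartheta=\hat\theta U_1$. Its components tangent to the level sets of $\rho_2$ tend to zero, and
$$\vartheta(N_2)=e^hP+O(\delta|U_1|).$$
By Lemma 4.3 and Corollary 6.5, $\vartheta$ is therefore continuous. On the boundary it is a positive multiple of $\partial\rho_2(f)$, and the multiple is bounded above and below.

Choose locally a constant vector $e$ transversal to $\partial\Omega_2$. Then (7.1) applies to $\log\vartheta(e)$ and to the ratios $\vartheta_j/\vartheta(e)$. By the chain rule it holds for $\vartheta$. Since $\hat\theta=\partial\rho_1+O(\delta)$, Leibniz' rule gives the lemma with $|D^kF|$ in place of $|D^{k-1}U_2|$.

It remains to show that
$$|D^kF|\le C|D^{k-1}U_2|+C\delta^{\mu+\kappa-k}.$$
This is trivial for $\mu<1$, and follows from the chain rule for $\mu>1$. If $\mu=1$, then $F'=O^*(1)$, and $\partial\rho_2\cdot F'$ is bounded by Lemmas 4.4(a) and 2.3(c). The tangential derivatives of $U_2$ are $O^*(\delta^{-1/2})$. The chain rule again gives the estimate. ∎

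**Theorem 7.2 (Main Theorem).** *The maps $F$ and $G$ extend smoothly to the closures.*

**Proof:** Let $\Theta=|z|^2+|w|^2$, which is continuous on both closures. For large $t$ and small $\varepsilon>0$, put
$$g_\varepsilon(y)=y^{\mu+\kappa/2-1-k}(1+\varepsilon/y)^\kappa,\qquad K_\varepsilon=\max_{i}\sup_M\frac{e^{t\Theta}|D^kU_i|}{g_\varepsilon(\delta_i)}.$$
Here $|D^kU_i|$ is the maximum of $|\partial_e^kU_i\,e'|$ over unit vectors $e,e'$. The quotient tends to zero at the boundary, so the supremum is attained.

Suppose $K_\varepsilon\to\infty$ as $\varepsilon\to0$. Then the maximum points approach the boundary. By symmetry we may assume that the maximum is attained for $i=1$, at a point $p_0$ with coordinates $z_0,w_0$ and height $\delta_0$.

Integration along normals gives
$$|D^{k-1}U_i|\le CK_\varepsilon\,\delta\,g_\varepsilon(\delta)e^{-t\Theta},\qquad \delta\le\delta(t).$$
The constant is independent of $t$ and $\varepsilon$, because $\Theta$ is uniformly continuous. By Lemma 7.1 the same bound holds for $|\partial\rho_1\cdot D^kU_1|$.

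Choose $e,e'$ attaining the maximum, and define the holomorphic vector field
$$X=\frac{\exp\big(t\Theta(p_0)+2t\langle z-z_0,z_0\rangle+2t\langle w-w_0,w_0\rangle\big)}{K_\varepsilon g_\varepsilon(\delta_0)}\;\partial_e^kU_1\,e'.$$
Then $|X(p_0)|=1$. Where $\delta_0/2\le\delta\le2\delta_0$, we have
$$|X|\le Ce^{-t|z-z_0|^2},\qquad |\partial\rho_1(X)|\le C\delta.$$
So the complex integral curve $\Phi$ through $p_0$ exists and stays in this region for $|\zeta|\le r$, where $r>0$ is independent of $t$.

Average over $|\zeta|=r$. The mean of $\log|\Phi'|$ is at least $0$, and the mean of $|\Phi-z_0|^2$ is at least $r^2$. Hence
$$0\le\log C-tr^2,$$
which is false for large $t$.

Thus $K_\varepsilon$ stays bounded along a sequence $\varepsilon\to0$, and
$$D^kU_i=O(\delta^{\mu+\kappa/2-1-k}).$$
Integrate, and use $G'=U_1\circ G$ and $F'=U_2\circ F$. This gives $F,G\in C^{\mu+\kappa/2}$, contrary to the definition of $\mu$. ∎

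Theorem A follows, since the two extensions are mutually inverse.

**Proof of Theorem B:** The boundaries are connected. By the Bochner–Hartogs theorem for continuous CR functions [W], $f$ extends to a map $F$ holomorphic in $\Omega_1$ and continuous on its closure.

For $w\notin\partial\Omega_2$, the fibre $F^{-1}(w)$ is compact and analytic, hence finite. Counting by degree, it consists of one simple point if $w\in\Omega_2$ and is empty otherwise. So $F(\Omega_1)\subset\overline\Omega_2$.

Suppose $F(p)\in\partial\Omega_2$ for some $p\in\Omega_1$. Translate $F$ slightly inward near $p$, apply the first estimate of Lemma 2.1 in $\Omega_2$, and let the translation tend to zero. This shows that $F$ maps a neighbourhood of $p$ into $\partial\Omega_2$. By connectedness it maps all of $\Omega_1$ there, a contradiction.

Hence $F$ is a biholomorphism onto $\Omega_2$, and Theorem A applies. The last assertion of Theorem B follows from this argument and Theorem A. ∎

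**Remark 7.3.** Bounded holomorphic coordinates are used in three global steps: the maximum principle in Lemma 6.1, the construction of $H$ in Lemma 6.3, and the weight in Theorem 7.2. Some such hypothesis is necessary, in view of the examples in [Ba1].

## Appendix A. Comparison with the Levi Form

We prove Lemma 3.1 and omit the index $i$. Let $V$ be a bounded linear combination of the vectors $\partial_j\Phi(0)$. By Lemma 2.1, both $\partial\rho(V)$ and $\partial\bar\partial\rho(V,\bar V)$ are $O^*(\delta)$.

Extend the tangential part of $V$ to a smooth section $V_0$ of $\ker\partial\rho$ with bounded derivatives. Put $\Lambda=\lambda(V_0,\bar V_0)$. This function is nonnegative on the boundary and is $O^*(\delta)$ at the nearest boundary point. Cauchy–Schwarz, and the inequality $|\nabla\Lambda|^2\le C\Lambda$ along the boundary, give
$$\lambda(\cdot,\bar V_0)=O^*(\delta^{1/2}),\qquad (N-\bar N)\Lambda=O^*(\delta^{1/2}).\tag{A.1}$$

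Applying $\partial$ to (3.1) yields
$$0=\partial\lambda+\partial\alpha\wedge\bar\partial\rho-\alpha\wedge\partial\bar\partial\rho-\partial\rho\wedge\partial\bar\alpha.$$
Evaluate this on $(N,V_0,\bar V_0)$ and on $(V_0,W_0,\bar N)$, where $W_0$ is a second field of the same kind. Cartan's formula for $\partial\lambda$ and (A.1) give
$$\partial\bar\alpha(V_0,\bar V_0)=N\Lambda+|\alpha(V_0)|^2+O^*(\delta^{1/2}),\qquad \partial\alpha(V_0,W_0)=O^*(\delta^{1/2}).\tag{A.2}$$
Thus $d\omega(V_0,\bar V_0)=(N-\bar N)\Lambda+O^*(\delta^{1/2})$. By (A.1), (A.2) and polarisation, $\Phi^*d\omega$ is small.

Finally, suppose $dh+\Phi^*\omega$ is small with its derivatives. In the expansion of $e^{-h}\partial\bar\partial(\rho e^h)$, the terms containing $\partial\rho\cdot\bar\partial h$ cancel the mixed terms of (3.1). In the direction $V$, (A.1) and (A.2) then give
$$e^{-h}\partial\bar\partial(\rho e^h)=\Lambda+\rho\big(|\alpha(V_0)|^2-\partial\bar\alpha(V_0,\bar V_0)\big)+O(\delta^{1+c})=\Lambda-\rho\,\tfrac12(N+\bar N)\Lambda+O(\delta^{1+c}).$$
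By Taylor's formula, the main term is the value of $\Lambda$ at the nearest boundary point, up to $O(\delta^2)$. That value is nonnegative. Since $y=-\rho e^h$, the lemma follows. ∎
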